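\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Baire}{\mathcal N}
\newcommand{\Seq}{\mathsf S}
\newcommand{\Pow}{\mathcal P}
\newcommand{\I}{\mathcal I}
\newcommand{\LO}{\mathrm{LO}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\Hub}{\operatorname{Hub}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}
\newcommand{\cat}{{}^{\frown}}

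\title{Unbounded families of low Borel equivalence relations and ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine which Borel classes contain a universal equivalence
relation, and which contain an ideal that is universal under Borel
reducibility. For every Borel equivalence relation $F$ we construct a
$\Delta^0_3$ ideal on $\N$, and an $F_\sigma$ linear subspace of
$\R^\N$, whose coset relations are not Borel reducible to $F$.
Thus there is no universal $\Pi^0_\xi$ or $\Sigma^0_\xi$ equivalence
relation for any $\xi\geq3$, and no countable list of Borel benchmarks
dominates the $\Pi^0_3$ relations. The same ideals refute Farah's
conjecture that every $F_{\sigma\delta}$ ideal is countably determined
by closed approximations. More generally, no Borel-parametrized family
of hereditary sets contains all $\Delta^0_3$ ideals. The representation
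theorems of Mazur and Solecki therefore have no analogue for
$F_{\sigma\delta}$ ideals.
\end{abstract}

\section{Introduction}
\subsection{Universality and its history}
The complexity of a classification problem is usually reported by
comparing it with a short list of standard equivalence relations.
The most useful entries on such a list are universal for a natural
class. Equality of reals is universal for $G_\delta$ relations
\cite{HKL}, and bounded difference of real sequences plays this role
for $K_\sigma$ relations \cite{Rosendal}. Equality of countable sets
of reals is universal for the $\Pi^0_3$ orbit relations of $S_\infty$
\cite{HjKL}. There are universal analytic equivalence relations
\cite{LR}, but there is no universal Borel one \cite{FS}. The last
result is proved with a jump operation that raises Borel rank, so it
does not decide what happens within a fixed Borel class.

The level $\Pi^0_3$ contains most of the familiar benchmarks; see
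\cite[Section~15.2]{Gao}. Wang \cite{WangBench} has recently completed
their comparison. His matrix has three maximal vertices: the
null-sequence relation $c_0$, measure equivalence $\equiv_m$, and the
jump $\ell_\infty^+$. This raises the question whether some further
$\Pi^0_3$ relation lies above the whole level. We show that no Borel
relation of any rank does so. The obstruction already occurs among
relations of the two most common forms, those given by ideals on $\N$
and those given by sequence spaces.

For ideals, universality is closely tied to a second problem. Mazur
\cite{Mazur} represented all $F_\sigma$ ideals, and Solecki
\cite{Solecki} all analytic P-ideals, by lower semicontinuous
submeasures. In his work on liftings of homomorphisms between quotient
Boolean algebras, Farah \cite{Farah} proposed a description of all
$F_{\sigma\delta}$ ideals by sequences of closed hereditary sets.
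We shall see that a class of ideals is bounded under Borel reducibility
exactly when one Borel recipe, all of whose outputs are ideals, produces
every member of the class. One construction then settles both problems.

\subsection{Results and the questions they settle}
Definitions are collected in Section~\ref{sec:prelim}. For a subgroup
$H$ of an abelian Polish group, $E_H$ is the relation $x-y\in H$.
In particular, for an ideal $\I$, the relation $E_\I$ is
$A\mathbin\triangle B\in\I$.

\begin{theorem}[Ideals]\label{main:ideals}
For every Borel equivalence relation $F$ there is a $\Delta^0_3$ ideal
$\I$ on $\N$ such that
\[
 E_\I\nleq_B F.
\]
\end{theorem}
Every $F_\sigma$ ideal gives a relation below $\ell_\infty$ by
Rosendal's theorem \cite{Rosendal}, so $\Delta^0_3$ cannot be replaced
by $\Sigma^0_2$. The theorem also shows that no Borel ideal contains
copies of all $F_{\sigma\delta}$ ideals among its restrictions.

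\begin{theorem}[Sequence spaces]\label{main:spaces}
For every Borel equivalence relation $F$ there is an $F_\sigma$ linear
subspace $X$ of $\R^\N$ such that
\[
 E_X\nleq_B F.
\]
\end{theorem}
The closest earlier result is Wang's theorem that there is no universal
$F_\sigma$ equivalence relation \cite{WangFsigma}. That paper also works
with coset relations and Baire measurable reductions, and we claim no
priority for this approach. In Theorems~\ref{main:ideals}
and~\ref{main:spaces} the target has arbitrary Borel rank, and the proofs
exclude Baire measurable reductions as well. For computable reducibility
on $\N$, the absence of complete $\Pi^0_n$ relations for $n\geq2$ was
proved by Ianovski, Miller, Ng, and Nies \cite{IMNN}.

A family of sets is \emph{hereditary} if it is closed under subsets.
Let $\mathcal H_0$ consist of the closed hereditary subsets of
$\Pow(\N)$. For $0<\xi<\omega_1$, let $\mathcal H_\xi$ consist of the
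countable intersections of countable unions of sets from
$\bigcup_{\eta<\xi}\mathcal H_\eta$.

\begin{theorem}[Closed approximations]\label{main:farah}
For every $\xi<\omega_1$ there is a $\Delta^0_3$ ideal that does not
belong to $\mathcal H_\xi$. In particular, some $F_{\sigma\delta}$ ideal
is not a countable intersection of hereditary $F_\sigma$ sets.
\end{theorem}
Farah \cite{Farah} considered ideals of the form
\begin{equation}\label{eq:farah}
 \bigcap_n\{A: A\text{ is covered by a finite set and }
 d\text{ members of }\mathcal K_n\},
\end{equation}
where the $\mathcal K_n$ are closed and hereditary. Such ideals are said
to be countably determined by closed approximations. The assertion that
all $F_{\sigma\delta}$ ideals are of this kind is known as Farah's
conjecture; see \cite{Hrusak,HM}, where the ideals in $\mathcal H_1$ are
called \emph{weakly Farah}. Every set of the form \eqref{eq:farah} lies
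in $\mathcal H_1$. Thus Theorem~\ref{main:farah} refutes the conjecture
for every $d$, together with its weak form.

For hereditary sets that need not be ideals there are two relevant
precedents. Dyck proved that every hereditary Borel set belongs to some
$\mathcal H_\xi$; see \cite[Section~28]{Kechris}. Dougherty
\cite{Dougherty} showed that the hierarchy of such monotone definitions
differs from the Borel hierarchy, starting at level three.
Theorem~\ref{main:farah} shows that the discrepancy has no countable
bound, even for ideals.

\begin{theorem}[No representation theorem]\label{main:families}
Let $P$ be a standard Borel space, and let $U\subseteq P\times\Pow(\N)$
be a Borel set all of whose sections $U_e$ are hereditary. Then some
$\Delta^0_3$ ideal is not a section of $U$.
\end{theorem}
The descriptions of Mazur, Solecki, and Farah each define a set $U$ of
this kind. The theorem therefore rules out every repair of Farah's
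conjecture that retains this feature.

\subsection{Scope and the universality table}
A \emph{Borel bound} for a class of equivalence relations is a Borel
equivalence relation to which all of them Borel reduce. A member of the
class that is a Borel bound is \emph{universal}. We apply both terms to
ideals through the relations $E_\I$. Table~\ref{tab:universal} records
existence by $Y$ and nonexistence by $N$. A dash means that the class
contains no ideal. The positive entries are classical, and the first
entry in the $\Sigma^0_2$ row is the theorem of \cite{WangFsigma}.
The table concerns arbitrary relations on Polish spaces and makes no
assertion about orbit relations.

\begin{table}[htbp]
\centering
\begin{tabular}{lcccc}
\toprule
&\multicolumn{2}{c}{Equivalence relations}&\multicolumn{2}{c}{Ideals}\\
Class & universal & Borel bound & universal & Borel bound\\
\midrule
$\Delta^0_1,\ \Sigma^0_1$ & Y & Y & -- & --\\
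$\Pi^0_1,\ \Delta^0_2,\ \Pi^0_2$ & Y & Y & -- & --\\
$K_\sigma$ & Y & Y & Y & Y\\
$\Sigma^0_2$ & N & N & Y & Y\\
$\Delta^0_\xi,\ \Sigma^0_\xi,\ \Pi^0_\xi\quad(3\leq\xi<\omega_1)$
 & N & N & N & N\\
\bottomrule
\end{tabular}
\caption{Universal members and Borel bounds at every level.}
\label{tab:universal}
\end{table}

After the preliminaries, Section~\ref{sec:table} deduces the table from
the main theorems. It also shows that exactly $\aleph_1$ Borel benchmarks
are needed to dominate the $\Pi^0_3$ level. Section~\ref{sec:families}
converts a Borel bound into a Borel family of subgroups. The ideals are
constructed in Section~\ref{sec:ideals} and the sequence spaces in
Section~\ref{sec:spaces}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Reductions, ideals, and Borel families}
A \emph{reduction} of $E$ to $F$ is a map $f$ with
$x\,E\,y\Leftrightarrow f(x)\,F\,f(y)$, and $E\leq_BF$ means that there
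is a Borel reduction. All pointclasses are boldface. Thus $\Pi^0_3$ is
$F_{\sigma\delta}$, and $\Delta^0_3$ consists of the sets that are both
$F_{\sigma\delta}$ and $G_{\delta\sigma}$. Equality on $Y$ is $\id(Y)$.

For a countably infinite set $I$, the power set $\Pow(I)=2^I$ is a
compact abelian group under symmetric difference. An \emph{ideal} on $I$
is a hereditary family that is closed under finite unions, contains all
finite sets, and omits $I$. A bijection transfers an ideal on $I$ to one
on $\N$ without affecting any property considered here. The hereditary
closure of a compact family is compact. Hence $\mathcal H_1$ is exactly
the class of countable intersections of hereditary $F_\sigma$ sets.

A \emph{Borel family} of subsets of a Polish space $V$ is the family of
sections $U_e=\{v:(e,v)\in U\}$ of a Borel set $U\subseteq P\times V$,
where $P$ is standard Borel. In a Borel family of subgroups, or of
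hereditary sets, \emph{every} section must have the stated property.

\subsection{Category and boundedness}
The quantifier $\forall^*x$ means ``for comeager many $x$.''
A comeager subgroup of a Polish group meets all its cosets, and is
therefore the whole group. Let $\LO$ be the compact space of strict
linear orders on $\N$, and let $\WO\subseteq\LO$ be the set of
well-orders. We use two classical theorems.
\begin{enumerate}
\item The Montgomery--Novikov theorem \cite[Theorem~16.1]{Kechris}:
if $P$ is standard Borel, $V$ is Polish, and $B\subseteq P\times V$ is
Borel, then $\{e:\forall^*x\ (e,x)\in B\}$ is Borel.
\item The boundedness theorem \cite[Section~31]{Kechris}: the order
types of the members of an analytic subset of $\WO$ are bounded below
$\omega_1$.
\end{enumerate}

\subsection{Trees}
Put $\Seq=\N^{<\N}$ and $\Baire=\N^\N$. We write $s\sqsubseteq t$ if $s$
is an initial segment of $t$, and $s\sqsubset t$ if it is a proper one.
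For $s\in\Seq$ and $p\in\Baire$ let
\[
 N_s=\{q\in\Baire:s\sqsubset q\},\qquad b_p=\{p|n:n\in\N\}.
\]
A \emph{tree} is a subset of $\Seq$ closed under initial segments.
A node \emph{splits} in a tree if it has at least two immediate
successors there. A tree is \emph{well-founded} if it contains no $b_p$.
A \emph{chain} is a set of pairwise $\sqsubseteq$-comparable nodes.

The \emph{label} $o(s)$ of a nonempty $s\in\Seq$ is its last entry.
We set $o(\varnothing)=\infty$, and extend each ${\prec}\in\LO$ by
declaring $n\prec\infty$ for all $n$.

\section{The universality theorem and established inputs}\label{sec:table}
This section assumes Theorems~\ref{main:ideals} and~\ref{main:spaces}.
It is not used in their proofs.

\begin{theorem}\label{thm:table}
All entries of Table~\ref{tab:universal} are correct.
\end{theorem}
\begin{proof}
An open equivalence relation has countably many classes, all open, and
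so reduces to $\id(\N)$. A $G_\delta$ equivalence relation reduces to
$\id(2^\N)$ by \cite{HKL}. No ideal is $G_\delta$, since an ideal is a
dense proper subgroup.

By Rosendal's theorem \cite{Rosendal}, every $K_\sigma$ equivalence
relation reduces to $E_{\ell_\infty}$ on $\R^\N$. Let $\mathcal B$ be
the ideal of subsets of $\N\times\Z$ whose vertical sections have
uniformly bounded finite size. It is $K_\sigma$, and
$x\mapsto\{(n,k):k\leq x_n\}$ reduces $E_{\ell_\infty}$ to
$E_{\mathcal B}$. Since $F_\sigma$ ideals induce $K_\sigma$ relations,
this gives the remaining positive entries.

The relation $E_H$ is a continuous preimage of $H$. The negative entries
therefore follow from Theorems~\ref{main:ideals} and~\ref{main:spaces}.
\end{proof}

\begin{theorem}[Cofinality]\label{thm:cofinality}
Let $\Gamma$ be $\Sigma^0_\xi$ with $\xi\geq2$ or $\Pi^0_\xi$ with
$\xi\geq3$. There is a strictly $\leq_B$-increasing $\omega_1$-sequence
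of $\Gamma$ equivalence relations such that every $\Gamma$ equivalence
relation reduces to one of its terms. No countable family of Borel
equivalence relations has the latter property.
\end{theorem}
\begin{proof}
The disjoint sum of such a countable family would be a Borel bound,
contrary to Theorem~\ref{main:spaces}.

Let $U\subseteq\Baire\times\Baire^2$ be a $\Gamma$ set whose sections are
all the $\Gamma$ subsets of $\Baire^2$. The set of $e$ for which $U_e$ is
an equivalence relation is coanalytic. It is therefore an increasing
union of Borel sets $B_\alpha$, $\alpha<\omega_1$. Every Borel subset of
a Polish space is the image of a closed subset of $\Baire$ under a
continuous bijection, whose inverse is Borel
\cite[Theorems~13.7 and~15.1]{Kechris}. Choose such bijections
$\pi_\alpha:C_\alpha\to B_\alpha$, and define a relation on
$C_\alpha\times\Baire$ by
\[
 (d,x)\,F_\alpha\,(d',x')\quad\Longleftrightarrow\quad
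 d=d'\ \text{ and }\ (x,x')\in U_{\pi_\alpha(d)}.
\]
These are $\Gamma$ equivalence relations. For $\alpha<\beta$, applying
$\pi_\beta^{-1}\pi_\alpha$ to the first coordinate reduces $F_\alpha$ to
$F_\beta$.

Given a $\Gamma$ equivalence relation $E$, pull it back to a closed
subset of $\Baire$ by a continuous bijection, and extend it by equality.
The result is some $U_e$, so $E\leq_BF_\alpha$ for some $\alpha$.
Since no $F_\alpha$ is a Borel bound, the sequence has a strictly
increasing subsequence of length $\omega_1$.
\end{proof}

\section{From a Borel bound to a Borel family}\label{sec:families}
A subgroup can be recovered from any reduction of its coset relation,
as the set of translations that generically preserve the image class.
This is a category counterpart of the compact averaging in
\cite[Section~4.2]{WangBench}. What matters here is that the same formula
defines a subgroup even when the map is not a reduction.

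\begin{proposition}\label{prop:family}
Let $V$ be an abelian Polish group and $F$ a Borel equivalence relation.
There is a Borel family of subgroups of $V$ that contains every subgroup
$H$ for which $E_H$ has a Baire measurable reduction to $F$.
\end{proposition}
\begin{proof}
Embed the domain of $F$ as a Borel subset of $2^\N$ and extend $F$ by
equality. Fix a base $(O_k)$ for $V$. For $e\in2^{\N\times\N}$ define
$f_e:V\to2^\N$ by
\[
 f_e(x)(n)=1\quad\Longleftrightarrow\quad
 (\exists k)\ \bigl(e(n,k)=1\text{ and }x\in O_k\bigr).
\]
The map $(e,x)\mapsto f_e(x)$ is Borel. By Montgomery--Novikov, the sets
\[
 U_e=\{v\in V:\forall^*x\ \ f_e(x+v)\,F\,f_e(x)\}
\]
form a Borel family. Clearly $0\in U_e$. If $u,v\in U_e$, then, since
translations preserve category, comeager many $x$ satisfy
\[
 f_e(x+u-v)\ F\ f_e(x+u)\ F\ f_e(x).
\]
Thus each $U_e$ is a subgroup.

Let $f$ be a Baire measurable reduction of $E_H$ to $F$. Each set
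$\{x:f(x)(n)=1\}$ is open modulo a meager set, so $f$ agrees with some
$f_e$ on a comeager set $D$. Fix $v\in V$. For the comeager many $x$ with
$x,x+v\in D$, we have $f_e(x+v)\,F\,f_e(x)$ if and only if $v\in H$.
Hence $U_e=H$.
\end{proof}

\begin{corollary}\label{cor:family}
For every Borel equivalence relation $F$ and countably infinite set $I$,
there is a Borel family of ideals on $I$ that contains every ideal $\I$
for which $E_\I$ has a Baire measurable reduction to $F$.
\end{corollary}
\begin{proof}
Take the family $(U_e)$ given by Proposition~\ref{prop:family} for
$V=\Pow(I)$, and form the Borel family
\[
 U'_e=\{A:\forall^*B\in\Pow(I)\ \ A\cap B\in U_e\}.
\]
For fixed $A$, the set $\{B:A\cap B\in U_e\}$ is a subgroup, so it is
comeager only if it is everything. Thus
$U'_e=\{A:\Pow(A)\subseteq U_e\}$. This family is hereditary, and it is
closed under finite unions because disjoint unions are symmetric
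differences. It equals $U_e$ when $U_e$ is an ideal. Restrict to the
Borel set of $e$ for which $U'_e$ contains the finite sets and omits $I$.
\end{proof}

Conversely, a Borel family of subgroups has the Borel bound defined by
$e=e'$ and $x-x'\in U_e$ on pairs $(e,x),(e',x')$. A class of subgroups
of $V$, or of ideals, therefore has a Borel bound exactly when it lies
in a Borel family of subgroups, or of ideals.

\section{Ideals}\label{sec:ideals}
To each order ${\prec}\in\LO$ we attach a family of trees. When $\prec$
is a well-order, the trees are well-founded and generate a $\Delta^0_3$
ideal. Otherwise a descending sequence lets us build a generic tree of
the family together with a generic branch through it. This use of
decreasing labels follows the spirit of Steel's tagged trees
\cite{Steel}.

\subsection{The generating trees}
Fix a bijection $\sigma\mapsto\code\sigma$ from $\Seq$ onto $\N$, and
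fix ${\prec}\in\LO$. By recursion on $\sigma\in\Seq$ we define a finite
set $\Hub(\sigma)\subseteq\Seq$ of \emph{hubs}. Let
$\Hub(\varnothing)=\{\varnothing\}$. Call $t\in\Seq$ \emph{admissible
for} $\sigma$ if some $h\in\Hub(\sigma)$ satisfies
\[
 h\cat\code\sigma\sqsubseteq t\qquad\text{and}\qquad o(t)\prec o(h).
\]
Set
\[
 \Hub(\sigma\cat\code t)=
 \begin{cases}
 \Hub(\sigma)\cup\{t\},&\text{if $t$ is admissible for $\sigma$},\\
 \Hub(\sigma),&\text{otherwise}.
 \end{cases}
\]
Let $T_\sigma$ be the tree of initial segments of members of
$\Hub(\sigma)$. For $z\in\Baire$ put
\[
 \Hub(z)=\bigcup_n\Hub(z|n),\qquad T_z=T_z^\prec=\bigcup_nT_{z|n}.
\]
Thus $z$ is a list of instructions, each of which may attach one finite
path to an existing hub. The first step of that path records all earlier
instructions. We shall use the following immediate consequence of the
definition:
\begin{equation}\label{eq:extension}
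 h\in\Hub(\sigma),\quad h\cat\code\sigma\sqsubseteq r,\quad
 \gamma\prec o(h)\quad\Longrightarrow\quad
 r\cat\gamma\in\Hub\bigl(\sigma\cat\code{r\cat\gamma}\bigr).
\end{equation}

\begin{lemma}\label{lem:structure}
The map $({\prec},z)\mapsto T_z^\prec$ is continuous. For every
$z\in\Baire$:
\begin{enumerate}
\item[(a)] every splitting node of $T_z$ belongs to $\Hub(z)$;
\item[(b)] if $h\in\Hub(z)$ and $h\cat\code\tau\in T_z$, then
$\tau\sqsubset z$;
\item[(c)] if $h\sqsubset h'$ both belong to $\Hub(z)$, then
$o(h')\prec o(h)$.
\end{enumerate}
If ${\prec}\in\WO$, then $T_z$ is well-founded.
\end{lemma}
\begin{proof}
It suffices to prove (a)--(c) with a finite $\sigma$ in place of $z$,
which we do by induction. Suppose that $t$ is admissible for $\sigma$,
as witnessed by $h$. By (b), $h\cat\code\sigma\notin T_\sigma$.
The nodes added in passing to $\sigma\cat\code t$ are therefore exactly
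those $s$ with $h\cat\code\sigma\sqsubseteq s\sqsubseteq t$. None of them
splits, and $t$ has no successor. The only old node to gain an immediate
successor is $h$, which gains $h\cat\code\sigma$. This preserves (a)
and (b). The old hubs comparable with $t$ are initial segments of $h$,
so (c) is preserved as well.

A node that first appears in $T_{z|(n+1)}$ has $\code{z|n}$ among its
entries. Consequently, if $m$ exceeds the lengths of all sequences coded
by entries of $s$, then $s\in T_z$ exactly when $s\in T_{z|m}$.
Each $T_\sigma$ depends on finitely many comparisons in $\prec$.
This proves continuity.

Finally let ${\prec}\in\WO$, and suppose $b_p\subseteq T_z$. By (c),
there is $n$ such that no $p|m$ with $m\geq n$ is a hub. By (a) none of
these nodes splits, so they are the only nodes of $T_z$ extending $p|n$.
But $p|n$ is an initial segment of a hub, a contradiction.
\end{proof}

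For ${\prec}\in\WO$ define
\[
 \I^\prec=\{A\subseteq\Seq: A\text{ is covered by a finite set and
 finitely many trees }T_z^\prec\}.
\]
No member of $\I^\prec$ contains an infinite chain. Hence $\I^\prec$ is
an ideal on $\Seq$, and
\begin{equation}\label{eq:separates}
 T_z^\prec\in\I^\prec,\qquad b_p\notin\I^\prec
 \qquad(z,p\in\Baire).
\end{equation}

\subsection{The Borel class of the ideal}
In this subsection ${\prec}\in\WO$ is fixed. Let $\mathcal K$ be the
closure of $\{T_z:z\in\Baire\}$ in $\Pow(\Seq)$.

\begin{lemma}\label{lem:closure}
Every $S\in\mathcal K$ either equals some $T_z$ or is covered by finitely
many sets $b_p$.
\end{lemma}
\begin{proof}
Let $T_{z_j}\to S$. Then $S$ is a tree, and each splitting node of $S$
splits in $T_{z_j}$ for all large $j$. By
Lemma~\ref{lem:structure}(a) and (c), labels strictly decrease along any
chain of splitting nodes of $S$. Every such chain is therefore finite.

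Suppose that some $h$ has infinitely many immediate successors
$h\cat\code\tau$ in $S$. By (a) and (b), each of these $\tau$ is an
initial segment of $z_j$ for all large $j$. They thus form an infinite
chain, whose union $z$ satisfies $z_j\to z$. Continuity gives $S=T_z$.

Suppose instead that $S$ is finitely branching. If it had infinitely many
splitting nodes, K\"onig's lemma would give $p$ such that every $p|n$
extends to a splitting node. That node either lies on $b_p$ or leaves
$b_p$ at a splitting node of length at least $n$. Hence $b_p$ would
contain infinitely many splitting nodes, which is impossible. So $S$ is
finitely branching with finitely many splitting nodes, and is a finite
union of chains.
\end{proof}

For $A\subseteq\Seq$ and $s\in\Seq$ write
$A_s=\{t\in A:s\sqsubseteq t\}$.

\begin{proposition}\label{prop:pi}
The ideal $\I^\prec$ is $\Pi^0_3$.
\end{proposition}
\begin{proof}
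Let $\mathcal J$ be the family of sets covered by a finite set and
finitely many members of $\mathcal K$. Once the finite set and the number
of members are fixed, this condition defines a projection of a compact
set. Thus $\mathcal J$ is $F_\sigma$. We claim that
\begin{equation}\label{eq:pi}
 A\in\I^\prec\quad\Longleftrightarrow\quad
 A\in\mathcal J\ \text{ and }\
 (\forall s)\ A_s\text{ is not an infinite chain}.
\end{equation}
For fixed $s$, the last condition says that $A_s$ is finite or has two
incomparable elements, and this is $F_\sigma$. The claim therefore proves
the proposition.

The forward implication is clear. Let $A\in\mathcal J\setminus\I^\prec$.
By Lemma~\ref{lem:closure},
\[
 A\subseteq T_{z_1}\cup\dots\cup T_{z_k}\cup b_{p_1}\cup\dots\cup b_{p_l}
\]
with distinct $p_i$; the finite set has been absorbed into the $b_{p_i}$.
Since $A\notin\I^\prec$, some $A\cap b_{p_i}$ is infinite. The trees
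$T_{z_j}$ are well-founded, so a long enough $s\sqsubset p_i$ belongs to
none of them, and to no $b_{p_j}$ with $j\neq i$. Then $A_s$ is an
infinite subset of $b_{p_i}$.
\end{proof}

\begin{proposition}\label{prop:sigma}
The ideal $\I^\prec$ is $\Sigma^0_3$.
\end{proposition}
\begin{proof}
For $h,\sigma\in\Seq$ put
\[
 R_{h,\sigma}(A)=\{\tau\sqsupseteq\sigma:
 A_{h\cat\code\tau}\neq\varnothing\}.
\]
The condition $\tau\in R_{h,\sigma}(A)$ is open in $A$. Hence the set
$G_{h,\sigma}$ of those $A$ for which $R_{h,\sigma}(A)$ is an infinite
chain is $G_\delta$. On this set, the union
$\zeta_{h,\sigma}(A)\in\Baire$ of the chain depends continuously on $A$.
Given a finite $Q\subseteq\Seq$ and finitely many pairs
$(h_i,\sigma_i)$, $i<k$, consider
\begin{equation}\label{eq:sigma}
 \Bigl\{A\in\bigcap_{i<k}G_{h_i,\sigma_i}:
 A\subseteq Q\cup\bigcup_{i<k}T_{\zeta_{h_i,\sigma_i}(A)}\Bigr\}.
\end{equation}
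We allow $k=0$. This is a relatively closed subset of a $G_\delta$ set,
and it is contained in $\I^\prec$. We show that these countably many
sets cover $\I^\prec$.

Let $A\subseteq Q\cup\bigcup_{i<k}T_{z_i}$ with $Q$ finite. We may assume
that the $z_i$ are distinct and that each $A\cap T_{z_i}$ is infinite.
Fix $i$. The tree generated by $A\cap T_{z_i}$ is infinite and
well-founded, so it has a node $h_i$ with infinitely many immediate
successors. By Lemma~\ref{lem:structure}(a) and (b),
$R_{h_i,\varnothing}(A)$ contains infinitely many initial segments
of $z_i$.

The same two properties show that, for each $j$, the set
$R_{h_i,\varnothing}(T_{z_j})$ either has at most one element or consists
of initial segments of $z_j$. Also $R_{h_i,\varnothing}(Q)$ is finite.
For a long enough $\sigma_i\sqsubset z_i$, the set $R_{h_i,\sigma_i}(A)$
is therefore an infinite set of initial segments of $z_i$. Thus
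$A\in G_{h_i,\sigma_i}$ and $\zeta_{h_i,\sigma_i}(A)=z_i$ for every $i$,
and $A$ belongs to \eqref{eq:sigma}.
\end{proof}

\subsection{Closed approximations}
For ${\prec}\in\WO$, let $\rk(n)$ be the order type of the predecessors
of $n$, and let $\rk(\infty)$ be the order type of $\prec$.
We now form the classes $\mathcal H_\xi$ in $\Pow(\Seq)$.

\begin{lemma}\label{lem:rank}
Let ${\prec}\in\WO$, $\mathcal C\in\mathcal H_\xi$, and
$h\in\Hub(\sigma)$ with $\rk(o(h))>\xi$. If $T_z\in\mathcal C$ for
comeager many $z\in N_\sigma$, then $b_p\in\mathcal C$ for comeager many
$p\in N_{h\cat\code\sigma}$.
\end{lemma}
\begin{proof}
We use induction on $\xi$. Choose $\gamma\in\N$ with $\rk(\gamma)=\xi$.
For an arbitrary $r\sqsupseteq h\cat\code\sigma$, put $h'=r\cat\gamma$
and $\sigma'=\sigma\cat\code{h'}$. By \eqref{eq:extension},
$h'\in\Hub(\sigma')$.

Suppose $\xi=0$. Some $z\in N_{\sigma'}$ has $T_z\in\mathcal C$, and
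$r\in T_z$. By heredity, the set of initial segments of $r$ belongs to
$\mathcal C$. Since $r$ was arbitrary and $\mathcal C$ is closed,
$b_p\in\mathcal C$ for all $p\in N_{h\cat\code\sigma}$.

Suppose $\xi>0$. The conclusion is preserved by countable intersections,
so we may assume $\mathcal C=\bigcup_n\mathcal C_n$ with
$\mathcal C_n\in\mathcal H_{\eta_n}$ and $\eta_n<\xi$. These sets are
Borel. By the Baire category theorem there are $n$ and
$\sigma''\sqsupseteq\sigma'$ such that $T_z\in\mathcal C_n$ for comeager
many $z\in N_{\sigma''}$. We have $h'\in\Hub(\sigma'')$ and
$\rk(o(h'))=\xi>\eta_n$. By induction, $b_p\in\mathcal C_n$ for comeager
many $p$ in the open set $N_{h'\cat\code{\sigma''}}\subseteq N_r$.
As $r$ varies, the union of these open sets is dense in
$N_{h\cat\code\sigma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:farah}]
Let ${\prec}\in\WO$ have order type greater than $\xi$. By
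Propositions~\ref{prop:pi} and~\ref{prop:sigma}, $\I^\prec$ is
$\Delta^0_3$. If it belonged to $\mathcal H_\xi$, then
Lemma~\ref{lem:rank} with $h=\sigma=\varnothing$ would contradict
\eqref{eq:separates}.
\end{proof}

In particular, the usual order of $\N$ already gives a counterexample to
Farah's conjecture.

\subsection{Ill-founded orders and boundedness}
\begin{lemma}\label{lem:ill-tree}
Let ${\prec}\in\LO\setminus\WO$, and let $D,D'\subseteq\Baire$ be
comeager. There are $z\in D$ and $p\in D'$ with $b_p\subseteq T_z^\prec$.
\end{lemma}
\begin{proof}
Fix $\gamma_0\succ\gamma_1\succ\cdots$ in $\N$, and dense open sets with
$\bigcap_kO_k\subseteq D$ and $\bigcap_kO'_k\subseteq D'$. Start with
$h_0=\sigma_0=\varnothing$. Suppose that $h_k\in\Hub(\sigma_k)$ and
$\gamma_k\prec o(h_k)$. Choose $r\sqsupseteq h_k\cat\code{\sigma_k}$ with
$N_r\subseteq O'_k$, and put $h_{k+1}=r\cat\gamma_k$. Then choose
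$\sigma_{k+1}\sqsupseteq\sigma_k\cat\code{h_{k+1}}$ with
$N_{\sigma_{k+1}}\subseteq O_k$. By \eqref{eq:extension},
$h_{k+1}\in\Hub(\sigma_{k+1})$, and $\gamma_{k+1}\prec o(h_{k+1})$.
The points $z=\bigcup_k\sigma_k$ and $p=\bigcup_kh_k$ are as required.
\end{proof}

\begin{theorem}\label{thm:ideal-bounded}
For every Borel family $(U_e)$ of hereditary subsets of $\Pow(\Seq)$
there is $\alpha<\omega_1$ such that the family omits $\I^\prec$ whenever
${\prec}\in\WO$ has order type at least $\alpha$.
\end{theorem}
\begin{proof}
Let
\[
 M=\bigl\{{\prec}\in\LO:(\exists e)\
 [\,(\forall^*z)\ T_z^\prec\in U_e\ \text{ and }\
 (\forall^*p)\ b_p\notin U_e\,]\bigr\}.
\]
By Lemma~\ref{lem:structure} and Montgomery--Novikov, $M$ is analytic.
If some ${\prec}\in M$ were ill-founded, Lemma~\ref{lem:ill-tree} would
give $b_p\subseteq T_z^\prec$ with $T_z^\prec\in U_e$ and
$b_p\notin U_e$. This contradicts heredity. Hence $M\subseteq\WO$, and
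the order types in $M$ lie below some $\alpha<\omega_1$. By
\eqref{eq:separates}, $M$ contains every well-order for which $\I^\prec$
belongs to the family.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main:ideals} and~\ref{main:families}]
Each $\I^\prec$ is $\Delta^0_3$, so Theorem~\ref{thm:ideal-bounded} gives
Theorem~\ref{main:families}. Applied to the family supplied by
Corollary~\ref{cor:family}, it shows that $E_{\I^\prec}$ has no Baire
measurable reduction to $F$ once $\prec$ is long enough.
\end{proof}

\begin{remark}
The condition ``$A_s$ is not an infinite chain'' in \eqref{eq:pi} does
not by itself pass to subsets. The whole formula defines a hereditary
family because $\prec$ is well-founded. A longer order leaves the Borel
rank of the formula unchanged, while Lemma~\ref{lem:rank} forces any
definition built from closed hereditary sets to become longer.
\end{remark}

\section{Sequence spaces}\label{sec:spaces}
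Heredity gives no obstruction at the $F_\sigma$ level, so we use addition
instead. We construct two families of vectors with rapidly growing
coordinates. The coordinates of two vectors may cancel, but only while a
sequence of labels is decreasing.

\subsection{The generating vectors}
A \emph{block with label} $\gamma$ is a sequence $(\gamma,l)\cat r$ with
$\gamma,l\in\N$ and $r\in\N^l$. For ${\prec}\in\LO$, let $W^\prec$ be the
tree of initial segments of finite concatenations of blocks with strictly
$\prec$-decreasing labels. Every element of $\Baire$ splits into blocks
in exactly one way. Hence $W^\prec$ is well-founded when ${\prec}\in\WO$.
Sequences of equal length will be added coordinatewise.

Fix a list $(s_u,t_u,k_u)_{u\in\N}$ of the triples in
$\Seq\times\Seq\times\Z$ whose first two terms have equal length, with
each triple occurring infinitely often. Call a pair $(s,t)$ \emph{linked}
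if, for some $u$,
\[
 s=s_u\cat u,\qquad t=t_u\cat u,\qquad |k_u|\leq u,\qquad
 s+t\in W^\prec.
\]
Either term of a linked pair determines $u$, and hence the other term.

Fix an injection
$j:\{0,1\}\times(\Seq\setminus\{\varnothing\})\to\N\setminus\{0\}$ with
$j(i,s)\geq o(s)$. Define the \emph{weight} $m(i,s)$ and the
\emph{value} $w(i,s)$ as follows. If $(s,t)$ is linked, with last entry
$u$, put
\[
 m(1,t)=j(0,s),\qquad w(1,t)=k_u-j(0,s)!\,.
\]
In all other cases, including all cases with $i=0$, put $m(i,s)=j(i,s)$
and $w(i,s)=j(i,s)!$. These definitions have three consequences.
\begin{enumerate}
\item[(i)] A pair $(i,s)$ of weight $m$ has value $\pm m!+k$ with
$|k|\leq m$.
\item[(ii)] Two distinct pairs have equal weight only if they are $(0,s)$
and $(1,t)$ with $(s,t)$ linked. In particular, the weight function is at
most two-to-one.
\item[(iii)] If $(s,t)$ is linked with last entry $u$, then
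$w(0,s)+w(1,t)=k_u$.
\end{enumerate}
For $(i,p)\in Z=\{0,1\}\times\Baire$ define
$v_{i,p}=v_{i,p}^\prec\in\Z^\N$ by
\[
 v_{i,p}(n)=w\bigl(i,p|(n+1)\bigr).
\]
This vector is continuous in $(i,p)$. It is Borel jointly in
$({\prec},i,p)$, since each condition $s\in W^\prec$ is open in $\prec$.
Let $X^\prec\subseteq\R^\N$ be the real linear span of all these vectors.

\begin{proposition}\label{prop:fsigma}
If ${\prec}\in\WO$, then $X^\prec$ is $F_\sigma$, and every nonzero
$x\in X^\prec$ satisfies $|x(n)|\to\infty$. In particular,
$X^\prec\cap\Z^\N$ is meager in $\Z^\N$.
\end{proposition}
\begin{proof}
Let $(i_l,p_l)$, $l<d$, be distinct points of $Z$, where $d\geq1$.
Since $W^\prec$ is well-founded, there is $n_0$ such that the pairs
$(i_l,p_l|n_0)$ are distinct and $(p_l+p_{l'})|n_0\notin W^\prec$ for all
$l,l'<d$. Let
\[
 B=\prod_{l<d}\bigl(\{i_l\}\times N_{p_l|n_0}\bigr).
\]
By (ii), for every $(i_l,q_l)_{l<d}\in B$ and $n\geq n_0$, the $d$ weights
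$m(i_l,q_l|(n+1))$ are distinct.

For an integer $C\geq1$ let
$\Lambda_C=\{\lambda\in\R^d:1/C\leq|\lambda_l|\leq C\text{ for all }l\}$,
and consider the continuous map
\[
 \Phi:\Lambda_C\times B\to\R^\N,\qquad
 \Phi\bigl(\lambda,(i_l,q_l)_{l<d}\bigr)=\sum_{l<d}\lambda_lv_{i_l,q_l}.
\]
If $n\geq n_0$ and $m$ is the largest of the $d$ weights above, then (i)
gives
\begin{equation}\label{eq:proper}
 \Bigl|\sum_{l<d}\lambda_lv_{i_l,q_l}(n)\Bigr|
 \geq\frac{m!}{C}-dC\bigl((m-1)!+m\bigr).
\end{equation}
The right side tends to infinity with $m$.

Take a sequence in $\Lambda_C\times B$ whose images converge. For each
$n\geq n_0$, inequality \eqref{eq:proper} bounds the weights at
coordinate $n$ along the sequence. By (ii), only finitely many initial
segments $q_l|(n+1)$ can then occur. A diagonal argument and compactness
of $\Lambda_C$ give a subsequence converging in $\Lambda_C\times B$.
Thus $\Phi$ has closed range.

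For each $d$, countably many of the open sets $B$ cover the set of
injective $d$-tuples in $Z$. Every nonzero element of $X^\prec$ is a
combination of $v_{i,p}$ over distinct points $(i,p)$, with nonzero
coefficients. Hence $X^\prec$ is the union of $\{0\}$ and countably many
closed ranges. Finally, by (ii), $m(i,q|(n+1))\to\infty$ as $n\to\infty$
for each fixed $(i,q)$. The growth assertion follows from
\eqref{eq:proper}.
\end{proof}

\subsection{Three generic points}
The next argument resembles Mostowski's construction of Cohen reals that
cannot be amalgamated \cite{Mostowski}. When one sequence is extended to
meet a dense set, another records the length of that extension.

\begin{lemma}\label{lem:ill-sum}
Let ${\prec}\in\LO\setminus\WO$, and let $D\subseteq\Baire$ and
$D'\subseteq\Z^\N$ be comeager. There are $p,q\in D$ such that
$v_{0,p}+v_{1,q}\in D'$.
\end{lemma}
\begin{proof}
Fix $\gamma_0\succ\gamma_1\succ\cdots$ in $\N$. It suffices to meet a
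countable list of requirements, each asking that one of $p$, $q$, and
$v_{0,p}+v_{1,q}$ lie in a given dense open set. Initial segments $s,t$
of $p,q$ of a common length determine the initial segment $c(s,t)$ of
$v_{0,p}+v_{1,q}$ of that length.

Before stage $n$ we shall have initial segments of $p$ and $q$, of equal
length, whose sum consists of $n$ complete blocks with labels
$\gamma_0,\dots,\gamma_{n-1}$. Append $\gamma_n$ to the first and $0$ to
the second, and call the results $s$ and $t$. We will choose $L\geq1$ and
$\rho,\rho'\in\N^L$ with
\[
 \rho(0)+\rho'(0)\geq L.
\]
The left side is the length entry of the new block. The sequences
$s\cat\rho$ and $t\cat\rho'$ can therefore be padded with zeros so that
their sum completes this block. In particular,
\begin{equation}\label{eq:live}
 (s\cat\rho)+(t\cat\rho')\in W^\prec.
\end{equation}

Let $O$ be the dense open set in the $n$th requirement. If the
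requirement concerns $p$, choose a nonempty $\rho$ with
$N_{s\cat\rho}\subseteq O$, let $L$ be its length, and put
$\rho'=(L,0,\dots,0)$. The case of $q$ is symmetric.

If the requirement concerns the sum, choose $L\geq1$ and $\kappa\in\Z^L$
such that every infinite extension of $c(s,t)\cat\kappa$ lies in $O$.
For $l<L$, recursively choose $u_l\geq\max\{L,|\kappa(l)|\}$ such that
the $u_l$th triple in our list is
\[
 \bigl(s\cat(u_0,\dots,u_{l-1}),\ t\cat(u_0,\dots,u_{l-1}),\
 \kappa(l)\bigr).
\]
Put $\rho=\rho'=(u_0,\dots,u_{L-1})$. By \eqref{eq:live}, every pair
$(s\cat(u_0,\dots,u_l),t\cat(u_0,\dots,u_l))$ is linked. Property (iii)
gives $c(s\cat\rho,t\cat\rho')=c(s,t)\cat\kappa$, so the requirement is
met.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:spaces}]
Let $(U_e)$ be the Borel family of subgroups of $\R^\N$ that
Proposition~\ref{prop:family} associates with $F$. Let $M$ be the set of
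${\prec}\in\LO$ for which some $e$ satisfies
\[
 (\forall^*p\in\Baire)\ \ v^\prec_{0,p},v^\prec_{1,p}\in U_e
 \qquad\text{and}\qquad
 (\forall^*c\in\Z^\N)\ \ c\notin U_e.
\]
This set is analytic by Montgomery--Novikov. Since every $U_e$ is closed
under addition, Lemma~\ref{lem:ill-sum} shows that $M\subseteq\WO$.
By boundedness, all sufficiently long well-orders lie outside $M$.

Take ${\prec}\in\WO\setminus M$. By Proposition~\ref{prop:fsigma},
$X^\prec$ is an $F_\sigma$ linear subspace that contains all
$v^\prec_{i,p}$ and meets $\Z^\N$ in a meager set. If it were equal to
some $U_e$, then $\prec$ would belong to $M$. Hence $E_{X^\prec}$ has no
Baire measurable reduction to $F$.
\end{proof}

\end{document}
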